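# Hodge numbers of surface singularities under bi-Lipschitz homeomorphisms

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

(1.1) The vanishing cohomology of an isolated hypersurface singularity carries Steenbrink's mixed Hodge structure [St]. Its equivariant Hodge numbers, and in particular the spectrum, are constant in $\mu$-constant families [Va]. One would like to know which geometric structure, weaker than the analytic one, determines them. For the log canonical threshold the topological form of this problem is raised in [Bu2], and a contact version is solved in [Mc].

Némethi [Ne] proved that the real Seifert form is equivalent to the spectral pairs taken modulo 2. This settles the problem for plane curves. For surfaces it does not separate the Hodge types $(2,0)$ and $(0,2)$.

In general the topological type does not even determine the multiplicity [O], so it is natural to take the metric into account. Among the known bi-Lipschitz invariants are the multiplicity of a surface ([FS], [BFS]), the type of its generic polar and discriminant curves in the normal case [NP], and the exponents of a Brieskorn–Pham singularity [W]. The log canonical threshold is invariant under those bi-Lipschitz maps which preserve the size of the equation [BF].

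In this paper we solve the metric problem for surfaces: *all the equivariant Hodge numbers of an isolated surface singularity in $\mathbb C^3$ are determined by the ambient bi-Lipschitz type of its zero set* (theorem (6.1)). The proof expresses the difference between the types $(2,0)$ and $(0,2)$ through Euler characteristics, signatures and monodromies of certain Riemann surfaces (sections 2 and 3). It then recovers these data from the metric (sections 4 and 5).

(1.2) Let $f:(\mathbb C^3,0)\to(\mathbb C,0)$ have an isolated critical point. We may assume that $f$ is a polynomial. Let $V$ be its zero set, $F$ its Milnor fiber and $n_\alpha$ the multiplicity of $\alpha\in(0,3)$ in its spectrum. Put $e(\theta)=e^{2\pi i\theta}$. We will use the following facts.

(a) ([St], [Ne]) One has $n_\alpha=n_{3-\alpha}$, and the generalized 1-eigenspace of the monodromy has dimension $2n_1$. For $0<\beta<1$, the generalized $e(-\beta)$-eigenspace has dimension $n_\beta+n_{\beta+1}+n_{\beta+2}$. The intersection form has signature $n_\beta-n_{\beta+1}+n_{\beta+2}$ on it.

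(b) ([Ne, (6.1)]) Let $p^{a,b}_\lambda$ be the primitive equivariant Hodge numbers. Fix $\lambda$ and $a+b$. Then the real Seifert form determines the sum of the $p^{a,b}_\lambda$ with $b$ even, and the sum of those with $b$ odd. For $\lambda\neq1$ the intersection form and the monodromy suffice.

(c) ([Bu1]) For $0<\beta<1$ one has $n_\beta=\dim \mathcal J(f^{\beta-\varepsilon})/\mathcal J(f^\beta)$, where $\mathcal J$ denotes the multiplier ideal.

(d) ([KN]) The signature of $F$ is strictly negative.

(1.3) *Definition:* Two germs $f,g$ with zero sets $V,V'$ are *ambient bi-Lipschitz equivalent* if there is a bi-Lipschitz homeomorphism $\varphi:(\mathbb C^3,0)\to(\mathbb C^3,0)$ with $\varphi(V)=V'$.

(1.4) The map $\varphi$ need not be subanalytic, preserve any orientation, or respect the other fibers of $f$. Objects attached to $g$ carry a prime. Unless otherwise stated, homology has complex coefficients. For $\theta\in\mathbb R/\mathbb Z$ we set $((\theta))=\{\theta\}-\frac12$ if $\theta\ne0$, and $((0))=0$.

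## 2. The level curves

(2.1) Let $f_d$ be the initial form of $f$. Let $\Gamma\subset\mathbb P^2$ be the reduced curve which it defines, and $\hat\Gamma\subset\mathbb C^3-\{0\}$ the cone over $\Gamma$.

Let $Y_0$ be the blow-up of the origin, with exceptional divisor $E_0$. Let $\pi:Y\to Y_0$ be a sequence of blow-ups over $E_0$ such that the reduced total transform $G=\sum E_j$ of $V$ has simple normal crossings. Denote by $\rho:Y\to\mathbb P^2$ the natural map.

Let $N_j$ and $b_j$ be the orders of $f$ and of the maximal ideal along $E_j$, and set
$$q_j=N_j/b_j\in[d,\infty].$$
All the $E_j$ are compact except the strict transform of $V$, for which $(N_j,b_j)=(1,0)$. For distinct indices write $E_{ij}=E_i\cap E_j$ and $E_{ijk}=E_{ij}\cap E_k$. Let $E_{ij}^\circ$ be $E_{ij}$ minus the triple points.

(2.2) A real number $u$ is *admissible* if it differs from all the $q_j$. The pair $(i,j)$ *crosses* $u$ if $q_i<u<q_j$. In that case $u>d$ and $\rho(E_{ij})\subset\Gamma$.

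For $x=(\beta,\gamma)\in\mathbb T:=(\mathbb R/\mathbb Z)^2$ put $x_j=N_j\beta+b_j\gamma\in\mathbb R/\mathbb Z$. Define
$$A_u(x)=\sum_{(i,j)}\chi(E_{ij}^\circ),\qquad S_u(x)=\sum_{(i,j)}\sum_k \#E_{ijk}\,((x_k)),$$
where $(i,j)$ runs over the pairs which cross $u$ and satisfy $x_i=x_j=0$.

(2.3) We give these numbers a geometric meaning. The construction combines the filtration of the Milnor fiber by polar quotients (cf. [LMW]) with A'Campo's model of the monodromy [A].

Fix an admissible $u>d$, a point $p\in\Gamma$ and a linear form $t$ with $t(p)\neq0$. Let $U\subset\mathbb P^2$ be a small closed ball or polydisc around $p$. For a compact set $\Delta\subset\mathbb C^*$ and $R>1$, set
$$\Pi=\{z:\ [z]\in U,\ t(z)\in\Delta\},\qquad \Pi_r=\{z\in r\Pi:\ R^{-1}\le |f(z)|/r^u\le R\}.$$

As $r\to0$, the sets $\Pi_r$ accumulate in $Y$ only on the curves $E_{ij}$ which cross $u$. Indeed, let $y_j$ be equations of the components through a limit point. Then $\sum(N_j-ub_j)\log|y_j|$ stays bounded, so its coefficients take both signs.

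Near a point of such a curve there are coordinates in which
$$f=y_1^{N_i}y_2^{N_j}y_3^{N_k},\qquad t=y_1^{b_i}y_2^{b_j}y_3^{b_k}.$$
Here $(N_k,b_k)=(0,0)$ if the point is not a triple point. The units can be absorbed because $q_i\neq q_j$. Moreover, $\rho^{-1}(\partial U)$ is transverse to the $E_{ij}$ and contains no triple point. Hence, for $r$ small, $(f,t)$ is a locally trivial fibration on $\Pi_r$.

Its fiber $C_{u,p}$ is a compact Riemann surface with boundary, which we call a *level curve*. The homology of $C_{u,p}$ carries two commuting monodromies $T_f$ and $T_t$.

The local equations give the following description. For each pair $(i,j)$ crossing $u$, take the unramified covering of $E_{ij}^\circ\cap\rho^{-1}(U)$ which they define. Its group is
$$\mathbb Z^2/\langle(N_i,b_i),(N_j,b_j)\rangle,$$
and $T_f,T_t$ act through the two generators of $\mathbb Z^2$. Its local monodromy around a point of $E_{ijk}$ is $-(N_k,b_k)$. The curve $C_{u,p}$ is obtained by joining these coverings by annuli at the triple points.

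(2.4) Let $H_*(C_{u,p})_x$ be the generalized eigenspace on which $(T_f,T_t)$ has eigenvalues $(e(\beta),e(\gamma))$. Let $\chi_{u,p}(x)$ be its Euler characteristic. Let $\sigma_{u,p}(x)$ be the signature of the hermitian intersection form on $H_1(C_{u,p})_x$.

If $p_1\in\Gamma-\{p\}$ is close to $p$, then $C_{u,p_1}$ is a union of discs. These are permuted when $p_1$ turns once around $p$ on a branch of $\Gamma$, with $f$ and $t$ fixed. Set $\tau_{u,p}(x)=\sum((\theta))$, where the sum is over the branches at $p$ and over the eigenvalues $e(\theta)$ of this permutation on $H_0(C_{u,p_1})_x$.

(2.5) **Proposition:** *There are universal constants $c_1=\pm\frac12$ and $c_2=\pm1$ such that*
$$A_u(x)=\int_\Gamma\chi_{u,p}(x)\,d\chi(p),\qquad S_u(x)=\sum_{p\in\Gamma}\big(c_1\sigma_{u,p}(x)+c_2\tau_{u,p}(x)\big).$$

*Proof:* Only the coverings with $x_i=x_j=0$ contribute to the $x$-eigenspace, each through a local system of rank one. Thus $\chi_{u,p}(x)=\sum\chi(E_{ij}^\circ\cap\rho^{-1}(p))$, which gives the first formula.

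The signature is additive when a surface is cut along an invariant system of circles. Let $Z$ be a connected component of one of the $E_{ij}$ under consideration.

If $\rho(Z)=\{p\}$, the Chevalley–Weil formula [CW] shows that $Z$ contributes $\pm2\sum((x_k))$ to $\sigma_{u,p}(x)$, the sum being over its triple points. It does not contribute to $\tau_{u,p}(x)$.

If $\rho(Z)$ is a curve, then $Z$ contributes only discs and annuli to $C_{u,p}$, hence nothing to $\sigma_{u,p}(x)$. Consider a point of $Z$ above $p$, with ramification index $a$ over the normalization of $\Gamma$. It gives as eigenvalues the $a$-th roots of $e(\pm x_k)$, where $x_k=0$ if the point is not a triple point. Its contribution to $\tau_{u,p}(x)$ is $\pm((x_k))$, because $\sum_{a\theta=\theta_0}((\theta))=((\theta_0))$.

All the signs depend only on orientation conventions. ∎

(2.6) Let $p$ be a smooth point of $\Gamma$, on a component of multiplicity $m$ in $f_d$. Choose coordinates $(s,y)$ on $U=U_1\times U_2$ in which $\Gamma$ is a graph over $U_1$. By Rouché's theorem, $C_{u,p}\to U_1$ is a branched covering of degree $m$.

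We call $p$ *ordinary* if $C_{u,p}$ has $m$ components for every admissible $u>d$, that is, if all these coverings are unbranched. The remaining points of $\Gamma$, including the singular ones, are *special*. By (2.3) there are finitely many of them. Denote by $\Gamma^\circ$ the set of ordinary points and by $\hat\Gamma^\circ$ the cone over it. At an ordinary point, $\sigma_{u,p}=\tau_{u,p}=0$.

If $u$ exceeds all the finite $q_j$, the fibration of (2.3) extends over $f=0$. Hence, at an ordinary point, the slice $V\cap\{t=r\}$ also consists of $m$ disjoint graphs over $U_1$.

(2.7) A *box* at $z\in\hat\Gamma$ is a set $\Pi$ as in (2.3), with $p=[z]$ and $\Delta$ a small disc centered at $t(z)$. Boxes form a basis of neighbourhoods of $z$. The covering $\tilde\Pi_r$ of $\Pi_r$ on which $\log f$ is defined is the product of $C_{u,p}$ with a convex set. Put
$$\mathcal H_u(z)=H_*(\tilde\Pi_r).$$
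Here $T_f$ acts as the deck transformation. For $z\in\hat\Gamma^\circ$ put also
$$\mathcal G(z)=H_1(r\Pi-V;\mathcal L),$$
where $\mathcal L$ is the rank one local system with monodromy 2 around $V$. This space has dimension $m-1$.

For $r$ small, an inclusion of two small boxes at $z$ induces isomorphisms of these groups, and so does an increase of $R$. Using inclusions of boxes at nearby points, $\mathcal H_u$ becomes a local system on each punctured line of $\hat\Gamma$. In the same way $\mathcal H_u$ and $\mathcal G$ become local systems on $\hat\Gamma^\circ$.

We use two kinds of loops. The *orbit* $o$ is $\theta\mapsto e(\theta)z$. For a branch of $\Gamma$ at a special point, the *meridian* $\mu$ turns once around the special line, in the cone over that branch, with $t$ constant. The holonomy of $\mathcal H_u$ along $o$ is $T_t$. Along $\mu$ it is the permutation of (2.4).

(2.8) **Lemma:** *Consider a component of $\Gamma$ with $m\geq2$. For a loop $c$ in the corresponding part of $\hat\Gamma^\circ$, let $2^{\kappa(c)}$ be the modulus of the determinant of the holonomy of $\mathcal G$. With a universal choice of the direction of transport, $\kappa(o)>0$. If $\mu$ is the meridian at a special point where $\Gamma$ is smooth, then $\kappa(\mu)\geq0$.*

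*Proof:* Near a smooth point of $\Gamma$, write $f=t^d\cdot(\text{unit})\cdot P$ on $Y_0$, where $P$ is a Weierstrass polynomial of degree $m$ in $y$. Let $\mathfrak d(t,s)$ be its discriminant.

Along a loop, the roots of $P$ describe a braid whose exponent sum is the winding number of $\mathfrak d$. The holonomy is the reduced Burau matrix of this braid, evaluated at 2, multiplied by 2 raised to the winding number of $t^d$. A standard generator of the braid group has Burau determinant $-2$. Therefore $\kappa$ is the winding number of $t^{d(m-1)}\mathfrak d$.

Both $o$ and $\mu$ bound holomorphic discs in the $(t,s)$-plane, and $\mathfrak d$ is holomorphic. The lemma follows from the argument principle. ∎

## 3. The spectrum in terms of the level curves

For a positive rational number $q$, a *circle of slope $q$* is a coset $\Lambda\subset\mathbb T$ of the subgroup $\{(s,-qs)\}_{s\in\mathbb R}$. We orient it by increasing $s$.

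Let $D_\Lambda$ be the sum of those $E_i$ for which $x_i=0$ on all of $\Lambda$. Equivalently, $q_i=q$ and $x_i=0$ at one point of $\Lambda$. This divisor is compact, and it is zero for all but finitely many circles. Let $K$ be the canonical class of $Y$, and put $B(x)=\sum_j((x_j))E_j$. For $x\in\Lambda$ define
$$M_\Lambda(x)=D_\Lambda\cdot B(x)\cdot(K+G)=-\sum_{E_i\subset D_\Lambda}\sum_{j\neq i}\chi(E^\circ_{ij})\,((x_j)).$$
The second equality is the adjunction formula. Below, $q+$ and $q-$ denote numbers slightly larger and slightly smaller than $q$.

(3.1) **Theorem:**

*a) For $0<\beta<1$,*
$$n_\beta-n_{\beta+2}=\sum_{\Lambda\ni(\beta,0)}M_\Lambda(\beta,0).$$

*b) Let $\Lambda$ have slope $q$. The jump of $M_\Lambda$ at $x\in\Lambda$ is $A_{q+}(x)-A_{q-}(x)$.*

*c) At a point $x=(0,\gamma)$ of $\Lambda$ one has $M_\Lambda(x)=S_{q+}(x)-S_{q-}(x)$.*

(3.2) *Remark:* The function $M_\Lambda$ is a constant plus a combination of sawtooth functions. Its derivative is constant away from the jumps, and its value at a jump is the mean of its two limits. Such a function on a circle is determined by its jumps and by one value. Every $\Lambda$ meets $\{\beta=0\}$. Therefore *the functions $A_u$ and $S_u$, given for all but finitely many $u$, determine all the differences $n_\beta-n_{\beta+2}$.*

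*Proof of theorem 3.1:* Let $0<\beta<1$ and $0\leq\gamma<1$ be rational, and let $x=(\beta,\gamma)$. Put
$$\Theta=\sum(N_j\beta+b_j\gamma)E_j,\qquad D=\sum_{x_j=0}E_j.$$
The divisor $D$ is compact, and $\lfloor(1-\varepsilon)\Theta\rfloor=\lfloor\Theta\rfloor-D$. Consider the exact sequence
$$0\to\mathcal O_Y(K-\lfloor\Theta\rfloor)\to\mathcal O_Y(K-\lfloor\Theta\rfloor+D)\to\mathcal F_x\to0.\tag{3.3}$$

Let $H=\rho^*\mathcal O(1)=-\sum b_jE_j$. On $D$ we have $\Theta\equiv-\gamma H$, and so
$$D-\lfloor\Theta\rfloor\equiv\tfrac12(G+D)+B(x)+\gamma H.$$
The Riemann–Roch theorem on $D$ gives, for every $l\in\mathbb Z$,
$$\chi(\mathcal F_x(lH))=c_D+\Phi_D\big(B(x)+(\gamma+l)H\big),\qquad \Phi_D(\Xi):=\tfrac12D\cdot\Xi\cdot(\Xi+K+G).\tag{3.4}$$
Here $c_D$ depends only on $D$.

**Part a).** We may assume that $\beta$ is rational, since otherwise both sides vanish. Take $\gamma=0$. By local vanishing [La, 9.4.1], the first two sheaves in (3.3) have no higher direct images on $\mathbb C^3$. Their direct images are $\mathcal J(f^\beta)$ and $\mathcal J(f^{\beta-\varepsilon})$. So $n_\beta=\chi(\mathcal F_x)$, by (1.2.c).

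Replacing $\beta$ by $1-\beta$ preserves $D$ and changes the sign of $B(x)$. Thus (3.4) gives
$$n_\beta-n_{1-\beta}=D\cdot B(x)\cdot(K+G).$$
Finally, $n_{1-\beta}=n_{\beta+2}$ and $D=\sum_{\Lambda\ni x}D_\Lambda$.

**Part b).** Along $\Lambda$, the quantity $x_j$ moves with speed $N_j-qb_j$. At a point where $x_j=0$, the function $((x_j))$ therefore jumps by $-\operatorname{sgn}(q_j-q)$. So $M_\Lambda$ jumps by
$$\sum_{E_i\subset D_\Lambda}\ \sum_{j:\,x_j=0}\operatorname{sgn}(q_j-q)\,\chi(E_{ij}^\circ)=A_{q+}(x)-A_{q-}(x).$$

**Part c).** Both sides vanish if $\gamma=0$ or if $D_\Lambda=0$. Otherwise $\gamma$ is rational, and we take $0<\gamma<1$. For small rational $s>0$ consider
$$x^+=(s,\ \gamma-qs),\qquad x^-=(s,\ 1-\gamma-qs).$$
These points lie on $\Lambda$ and on $-\Lambda$ respectively. For both of them the divisor $D$ equals $D_\Lambda$.

In both cases $\Theta=\pi^*(s\operatorname{div}f+\gamma_1E_0)$, where $\gamma_1$ stays in a compact subset of $(0,1)$. For small $s$, the divisor $s\operatorname{div}f+\gamma_1E_0$ has trivial multiplier ideal on $Y_0$. Apply local vanishing to $\pi$. The first arrow of (3.3) becomes an isomorphism after $R\pi_*$. Therefore
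$$\chi(\mathcal F_{x^\pm}(lH))=0\qquad\text{for all } l\in\mathbb Z.$$

Let $W=\sum_{j:\,x_j=0}\operatorname{sgn}(q_j-q)E_j$. As $s\to0$, we have $B(x^\pm)\to\pm B(x)-W/2$. Use (3.4) with the twist $l$ for $x^+$ and the twist $-l-1$ for $x^-$. In the limit, $\Phi_D$ takes the same value $-c_D$ at the two classes
$$-W/2\pm\big(B(x)+(\gamma+l)H\big).$$
Subtracting, we obtain
$$D\cdot\big(B(x)+(\gamma+l)H\big)\cdot(K+G-W)=0.$$
Since this holds for every $l$, it follows that $D\cdot B(x)\cdot(K+G-W)=0$. Hence
$$M_\Lambda(x)=D\cdot B(x)\cdot W=\sum_{E_i\subset D}\ \sum_{j:\,x_j=0}\operatorname{sgn}(q_j-q)\sum_k\#E_{ijk}\,((x_k)).$$
The last expression is $S_{q+}(x)-S_{q-}(x)$. ∎

## 4. The size of the equation and the tangent cone

(4.1) From now on $f,g,\varphi$ are as in (1.3), and both $f$ and $g$ have an isolated critical point.

The germ $V$ is irreducible. So the first integral homology group of its local complement is $\mathbb Z$, the isomorphism being the winding number of $f$. Thus $\varphi$ preserves winding numbers up to a global sign.

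Replacing $g(z)$ by $\overline{g(\bar z)}$ and $\varphi$ by $\bar\varphi$ changes this sign. It exchanges the Hodge types and inverts the monodromy, so it does not change the numbers $h^{a,b}_\lambda=h^{b,a}_{\bar\lambda}$. We may therefore assume that winding numbers are preserved. We fix a continuous logarithm of $(g\circ\varphi)/f$ outside $V$.

The next lemma uses the rescaling argument of [Sa] and [FS], with a moving base point.

(4.2) **Lemma:** *Let $z_k\to0$ and $r_k\to0$. Assume that suitable constant multiples of $f(z_k+r_kv)$ and $g(\varphi(z_k)+r_kv)$ converge, locally uniformly, to non-zero homogeneous polynomials $P(v)$ and $P'(v)$. Then a subsequence of*
$$\varphi_k(v)=\big(\varphi(z_k+r_kv)-\varphi(z_k)\big)/r_k$$
*converges to a bi-Lipschitz homeomorphism $h$ of $\mathbb C^3$ which maps $\{P=0\}$ onto $\{P'=0\}$. It matches their irreducible components, preserving multiplicities, degrees and normal orientations. In particular $\deg P=\deg P'$.*

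*Proof:* Apply the Arzelà–Ascoli theorem to the $\varphi_k$ and their inverses. By Hurwitz's theorem, $h$ matches the zero sets. It matches their irreducible components, since these are the closures of the connected components of the locus of topological manifold points.

The winding number of $P'\circ h$ along any loop equals that of $P$. Apply this to a small loop around a point which is smooth on the reduced cone and has smooth image. We get the assertion on multiplicities and normal orientations.

If $Z$ is an irreducible homogeneous surface, the torsion of $H^2(Z-\{0\};\mathbb Z)$ is cyclic of order $\deg Z$. This is proved in [BFS, §3], by means of the Gysin sequence. Since $h(0)=0$, the degrees agree. ∎

(4.3) **Proposition:** *There is a constant $c>1$ such that $c^{-1}|f|\leq|g\circ\varphi|\leq c|f|$ near $0$.*

*Proof:* For $0\leq k\leq d$, let $a_k(z)$ be the norm of the part of degree $k$ in the Taylor expansion of $f$ at $z$. The function $a_d$ is bounded below near 0. Let $\nu(z,r)$ be the least $k\leq d$ for which $a_k(z)r^k$ is maximal. It is monotone in $r$ and has at most $d$ jumps.

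The function $\log\max_ka_k(z)r^k$ of the variable $\log r$ has derivative $\nu(z,r)$. It is bounded at $r=1$ and tends to $\log|f(z)|$ as $r\to0$. Hence
$$-\log|f(z)|=\int_0^1\nu(z,r)\,\frac{dr}r+O(1).\tag{4.4}$$
Define $\nu'(z,r)$ in the same way, using $g$ at the point $\varphi(z)$.

We claim that there is an $L$ with the following property. If $|z|,r<1/L$, and both $\nu(z,\cdot)$ and $\nu'(z,\cdot)$ are constant on $[r/L,rL]$, then $\nu(z,r)=\nu'(z,r)$.

Otherwise there is a sequence of counterexamples with $L\to\infty$ and with fixed values $\nu\neq\nu'$. For $k\leq d$ and $k\neq\nu$ we have $a_kr^k\leq a_\nu r^\nu/L$. The terms of degree greater than $d$ are $O(r^{d+1})=o(a_\nu r^\nu)$. So a subsequence of $f(z+rv)/(a_\nu r^\nu)$ tends to a non-zero homogeneous polynomial of degree $\nu$. The same holds for $g$ and $\nu'$. This contradicts (4.2).

By the claim, $\nu(z,\cdot)$ and $\nu'(z,\cdot)$ agree outside a set whose measure for $dr/r$ is bounded independently of $z$. Now use (4.4). ∎

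(4.5) Apply (4.2) with $z_k=0$. We get $d=d'$. We also get a sequence $r_k\to0$ such that $\varphi(r_kv)/r_k$ tends to a bi-Lipschitz homeomorphism $h$ with $h(\hat\Gamma)=\hat\Gamma'$. We fix this sequence and this map $h$.

## 5. Intersection forms and orientations

Let $\omega=\pm1$ be the local degree of $\varphi$. It is also the degree of $h$.

(5.1) **Lemma:** *Let $X,X'$ be compact oriented manifolds with boundary, of dimension $2a$. Let $Q\subset\mathbb C^l$ be a compact convex body, and $w_0$ an interior point of $Q$. Let*
$$\psi=(\psi_1,\psi_2):X\times Q\to\operatorname{int}X'\times\mathbb C^l$$
*be an embedding of local degree $\omega$. Assume that some compact convex set $Q_0$ contains $\psi_2(X\times w_0)$ and misses $\psi_2(X\times\partial Q)$. Assume also that all the maps $\psi_2(\xi,\cdot)$ have degree $\delta=\pm1$ over $Q_0$. Then $\psi_{1*}:H_a(X)\to H_a(X')$ multiplies intersection numbers by $\omega\delta$.*

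*Proof:* Let $Z_1,Z_2$ be $a$-cycles in the interior of $X$. Then
$$\psi(Z_1\times w_0)\cdot\psi(Z_2\times Q)=\omega\,Z_1\cdot Z_2.$$
The first factor is a cycle of $X'\times Q_0$, homologous to $\psi_{1*}Z_1$. The second is a cycle of the pair $X'\times(\mathbb C^l,\mathbb C^l-Q_0)$. The Thom class of this pair pulls back to $\delta$ times the Thom class of $X\times(Q,\partial Q)$. So the second factor corresponds to $\delta\,\psi_{1*}Z_2$ under the Thom isomorphism. The left side therefore equals $\delta\,\psi_{1*}Z_1\cdot\psi_{1*}Z_2$. ∎

(5.2) **Proposition:** *One has $\omega=1$, and $\varphi$ induces an isomorphism $H_2(F)\to H_2(F')$ which preserves the monodromy and the intersection form.*

*Proof:* Consider the part of a Milnor ball where $R^{-1}\leq|f|/r\leq R$, and pass to the covering on which $\log f$ is defined. For $r$ small, this covering is the product of $F$ with a strip.

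By (4.1) and (4.3), $\varphi$ maps it equivariantly into a similar set for $g$, with a larger ball and a larger $R$. The same holds for $\varphi^{-1}$. The compositions are inclusions between sets of the same kind, and these are homotopy equivalences. So $\varphi$ induces an isomorphism in homology which commutes with the monodromy.

On the set considered, $\log g\circ\varphi-\log f$ is bounded, and its real part is bounded by $\log c$ in absolute value. Take $R\gg c$ and let $Q$ be a sufficiently tall rectangle in the strip. Then (5.1) applies with $\delta=1$, so the intersection form is multiplied by $\omega$. Both signatures are negative by (1.2.d), hence $\omega=1$. ∎

By (4.2) and (5.2), $h$ preserves the orientation of the surface $\hat\Gamma$.

(5.3) **Proposition:** *Let $u>d$ be admissible for both $f$ and $g$.*

*a) For $z\in\hat\Gamma$ and $r=r_k$ with $k$ large, $\varphi$ induces an isomorphism $\mathcal H_u(z)\to\mathcal H'_u(h(z))$ which commutes with the deck transformations.*

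*b) The map $h$ sends $\hat\Gamma^\circ$ onto $\hat\Gamma'^\circ$, and each special line onto a special line.*

*c) Fix finitely many loops based at $z$, all in $\hat\Gamma^\circ$ or all in one special line. For $k$ large, the isomorphism in a) carries the holonomy along each loop to the holonomy along its image under $h$. Moreover $\kappa=h^*\kappa'$.*

*d) Let $p=[z]$ be special, and let $\eta_p=\pm1$ be the degree of $h$ on the line $p$. Then the isomorphism in a) multiplies the intersection form of $C_{u,p}$ by $\eta_p$.*

*Proof:* a) Choose small boxes $\Pi^1,\Pi^3$ at $z$ and $\Pi^2,\Pi^4$ at $h(z)$ such that
$$h(\Pi^1)\subset\operatorname{int}\Pi^2,\qquad h^{-1}(\Pi^2)\subset\operatorname{int}\Pi^3,\qquad h(\Pi^3)\subset\operatorname{int}\Pi^4.$$
Choose the corresponding constants $R$ increasing by factors greater than $c$. For $k$ large, (4.3) and (4.5) show that $\varphi,\varphi^{-1},\varphi$ induce equivariant maps
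$$\tilde\Pi^1_r\to\tilde\Pi^2_r\to\tilde\Pi^3_r\to\tilde\Pi^4_r.$$
The composition of two consecutive maps is an inclusion, hence an isomorphism in homology. So all three maps are isomorphisms in homology.

b) The curve $\Gamma$ is smooth at $[z]$ if and only if the local fundamental group of $\mathbb C^3-\hat\Gamma$ at $z$ is $\mathbb Z$. The multiplicity $m$ is preserved by (4.2). The number of components of the level curves is preserved by a), and it is locally constant in the admissible number $u$. Hence $h$ preserves the ordinary points. The punctured special lines are the connected components of the rest of $\hat\Gamma$.

c) Cover the loops by finitely many chains of boxes of type $\Pi^1$. Pick a point of the loop in each consecutive overlap. At that point choose four boxes as in a), so small that they lie in the overlap or in its image. For $k$ large, a) applies to all these points at once. The resulting isomorphisms commute with the inclusions, because they all come from $\varphi$ and from the logarithm fixed in (4.1). So they commute with transport along the loops.

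The same argument applies to $\mathcal G$, since $\varphi^*\mathcal L'=\mathcal L$. This gives $\kappa=h^*\kappa'$.

d) Apply (5.1) to the map $\tilde\Pi^1_r\to\tilde\Pi^2_r$, with base coordinates $(\log f,\,t/r)$ and $(\log g,\,t'/r)$. The first coordinate changes by a bounded amount, as in (5.2). Choose the set $U$ of $\Pi^1$ very small compared with its disc $\Delta$, and take $k$ large. Then the second coordinate of the image is uniformly close to the one given by the restriction of $h$ to the line $p$. Let $Q$ be the product of a large rectangle with $\Delta$. The hypotheses of (5.1) hold with $\delta=\eta_p$. ∎

(5.4) Consider a branch of $\Gamma$ at a special point $p$. The cone over the punctured branch has fundamental group $\mathbb Z\mu\oplus\mathbb Zo$. Represent these two classes by loops close to the line $p$, and $\mu$ by a small loop. Since $h$ preserves the orientation of $\hat\Gamma$ and has degree $\eta_p$ on the line, we get
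$$h_*\mu=\eta_p\,\mu',\qquad h_*o=\eta_p\,o'+l\mu'\tag{5.5}$$
for some $l\in\mathbb Z$.

(5.6) **Proposition:** *For every special point and every branch at it, $\eta_p=1$ and $l=0$.*

*Proof:* We first prove that $\eta_p=1$, distinguishing three cases.

**Case 1: $\Gamma$ has at least two branches at $p$.** Near a point of the line $p$, consider the cones over two of the branches. The product of their classes, in cohomology with supports, is a positive multiple of the class of the line. The map $h$ preserves the orientation of $\mathbb C^3$ and of both cones. So it preserves the orientation of the line.

**Case 2: $\Gamma$ is unibranch and singular at $p$.** Take $u>d$ very close to $d$. In the chart $t\neq0$, the curve $C_{u,p}$ is given by $f_d(1,\cdot)+O(r)=\zeta$ with $|\zeta|=r^{u-d}$. By the Łojasiewicz inequality the term $O(r)$ is negligible. So $C_{u,p}$ is the Milnor fiber of $f_d(1,\cdot)$ at $p$. It consists of $m$ copies of the Milnor fiber of the branch, and $T_f^m$ acts on each copy as the monodromy of the branch.

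The intersection form and the monodromy of a fibered knot determine its Seifert form. Changing the sign of the intersection form changes the sign of the Seifert form. By (5.3.a) and (5.3.d), the signatures of the knots of the two corresponding branches differ by the factor $\eta_p$. Both knots are non-trivial closed positive braids. By [Ru], such knots have non-zero signatures, all of the same sign. Hence $\eta_p=1$.

**Case 3: $\Gamma$ is smooth at $p$.** Since $p$ is special, $m\geq2$. Suppose that $\eta_p=-1$. By (5.3.c) and (5.5), $\kappa(\mu)=-\kappa'(\mu')$. Both numbers are non-negative by (2.8), so both vanish. Then (5.5) gives $\kappa(o)=-\kappa'(o')$, which contradicts (2.8).

It remains to prove that $l=0$. Let $\Gamma_1$ be the component of $\Gamma$ which contains the branch. Let $\Gamma_1^\circ$ be the set of its ordinary points, and $\hat\Gamma_1^\circ$ the cone over this set. For a generic linear form $\ell$, the section $\{\ell=1\}$ gives the relation
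$$\sum\mu=\deg\Gamma_1\cdot o\qquad\text{in }H_1(\hat\Gamma_1^\circ),$$
where the sum is over all the punctures of $\Gamma^\circ_1$. We have shown that $h$ preserves all the meridians, and it preserves the degree by (4.2). Hence $h_*o=o'$ in homology, that is, $l\mu'=0$.

If there are at least two punctures, $\mu'$ has non-zero image in the homology of the base. If there is only one, then $\mu'=\deg\Gamma_1\cdot o'$. This is non-zero because a $\mathbb C^*$-bundle over an open curve is trivial. In both cases $l=0$. ∎

## 6. The invariance of the spectral pairs

(6.1) **Theorem:** *Let $f,g:(\mathbb C^3,0)\to(\mathbb C,0)$ have isolated critical points. Assume that a bi-Lipschitz homeomorphism of $(\mathbb C^3,0)$ maps $f^{-1}(0)$ onto $g^{-1}(0)$. Then $f$ and $g$ have the same equivariant Hodge numbers $h^{a,b}_\lambda$. In other words, they have the same spectral pairs, and in particular the same spectrum.*

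(6.2) *Remarks:* a) By (1.2.c), the jumping numbers of $f$ and the colengths of the multiplier ideals $\mathcal J(f^\beta)$, $0<\beta<1$, are ambient bi-Lipschitz invariants as well.

b) The metric is used in (4.3) and (5.3), and we make no claim about arbitrary homeomorphisms. The proof is also specific to surfaces. In higher dimension, the numbers $n_{\beta+k}$ are not determined by their sum, their alternating sum and one further linear combination.

*Proof of theorem 6.1:* We normalize $\varphi$ as in (4.1). We first show that $A_u=A_u'$ and $S_u=S'_u$ for every $u$ which is admissible for both germs. All four functions vanish for $u<d$, so let $u>d$.

Let $p$ be a special point, and let $p'$ be the special point which corresponds to it under $h$. By (5.3) and (5.6), there is an isomorphism $H_*(C_{u,p})\to H_*(C'_{u,p'})$ which preserves both monodromies and the intersection form. Hence $\chi_{u,p}=\chi'_{u,p'}$ and $\sigma_{u,p}=\sigma'_{u,p'}$. For each branch at $p$, the map $h$ carries the pair $(\mu,o)$ to $(\mu',o')$. So (5.3.c) gives $\tau_{u,p}=\tau'_{u,p'}$. Ordinary points do not contribute to $S_u$. Thus $S_u=S_u'$, by (2.5).

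Now let $\Gamma_1$ be a component of $\Gamma$. The number
$$\chi(\Gamma_1^\circ)=2-\dim H_1(\hat\Gamma_1^\circ)$$
is preserved by $h$. The function $\chi_{u,p}(x)$ is constant for $p\in\Gamma_1^\circ$. It is determined by the action of $T_f$ and of the orbit $o$ on $\mathcal H_u$. We distinguish two cases.

If $\Gamma_1$ contains a special point, then $h(o)$ is freely homotopic to $o'$ by (5.6). So this constant is the same for $f$ and $g$.

If $\Gamma_1$ contains no special point, then $\hat\Gamma_1^\circ$ is a $\mathbb C^*$-bundle of non-zero degree over a compact curve. So $o$ is a torsion class, and (2.8) forces $m=1$. For both germs the level curves along this component are then single discs, and the constants agree again.

By (2.5) we conclude that $A_u=A'_u$.

By (3.2), the differences $n_\beta-n_{\beta+2}$ are the same for $f$ and $g$. By (5.2) and (1.2.a), so are the numbers $n_\beta+n_{\beta+2}$, $n_{\beta+1}$ and $n_1=n_2$. Hence the spectra agree.

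Finally we consider the primitive Hodge numbers, which determine all the $h^{a,b}_\lambda$.

For $\lambda=1$ the possible types are $(2,2)$, $(2,1)$ and $(1,2)$, and $p_1^{2,1}=p_1^{1,2}$. These numbers are determined by the Jordan form of the monodromy.

For $\lambda=e(-\beta)\neq1$ the possible types are the $(a,b)$ with $0\leq a,b\leq2$ and $a+b\geq2$. By (5.2) and (1.2.b), the germs $f$ and $g$ share the numbers
$$p^{2,2}_\lambda,\qquad p^{2,1}_\lambda,\qquad p^{1,2}_\lambda,\qquad p^{1,1}_\lambda,\qquad p_\lambda^{2,0}+p_\lambda^{0,2}.$$
They also share $n_\beta=p_\lambda^{2,0}+p_\lambda^{2,1}+p_\lambda^{2,2}$. Therefore all the primitive Hodge numbers agree. ∎

## 7. Examples

We illustrate the formulas of section 3 in two cases.

(7.1) *Ordinary points.* Assume that $f_d$ defines a smooth curve, so that we can take $Y=Y_0$. For $u>d$ we have $S_u=0$, and $A_u$ is supported at $x=0$, where its value is $\chi(\Gamma)=d(3-d)$.

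The only circle which contributes is $\Lambda=\{d\beta+\gamma=0\}$. By (3.1.b) and (3.1.c), $M_\Lambda=d(d-3)((\beta))$. Thus, for $0<k<d$,
$$n_{k/d}-n_{k/d+2}=\tfrac12(d-3)(2k-d).$$
This agrees with the classical values $n_{k/d}=\binom{k-1}2$ and $n_{k/d+2}=\binom{d-k-1}2$.

(7.2) *Cuspidal tangent cones.* Let $f=f_d+t^{d+1}$. Assume that $f_d$ defines a reduced curve whose only singularities are $k$ ordinary cusps, none of them on the line $t=0$. At a cusp the level curve is
$$y_1^2+y_2^3=f/t^d\quad(d<u<d+1),\qquad y_1^2+y_2^3=-t\quad(u>d+1).$$
Its first homology has the characters $\pm(\frac56,-\frac{5d}6)$ in the first range, and $\pm(0,\frac56)$ in the second.

Consider the circle $\Lambda=\{(d+1)\beta+\gamma=\frac56\}$. By (3.1.b), $M_\Lambda$ jumps by $k$ at $\beta=\frac56$ and by $-k$ at $\beta=0$.

In the resolution of a cusp, the curve of multiplicity 6 meets curves of multiplicities 1, 2 and 3. So (3.1.c) gives
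$$M_\Lambda(0,\tfrac56)=k\Big[\big(\big(\tfrac56\big)\big)+\big(\big(\tfrac{10}6\big)\big)+\big(\big(\tfrac{15}6\big)\big)\Big]=\tfrac k2.$$
Hence $M_\Lambda=0$ for $0<\beta<\frac56$, and $M_\Lambda=k$ for $\frac56<\beta<1$. Here the Euler characteristics determine $M_\Lambda$ up to an additive constant, and the signature of the level curve fixes this constant.
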